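\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{thmtools,thm-restate}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Not}[thm]{Notation}
\newtheorem{Con}[thm]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\let\phi\varphi

\title{Hilbert's tenth problem for automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Matiyasevich's theorem for automorphisms of free groups. For $n\geq 2$, a subset of $\Aut(F_n)^m$ is a projection of the solution set of a finite system of equations over $\Out(F_{n+2})$, or over $\Aut(F_{n+2})$, exactly when it is recursively enumerable. From rank four on, no algorithm decides whether a finite system of equations has a solution in these groups, or in any of their finite index subgroups. The proof uses a centraliser of linearly growing automorphisms to pass to equations with automorphisms in a free group, and gives a negative answer to Makanin's question about such equations.
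\end{abstract}
\maketitle

\section{Introduction}

Fix a group $G$ and an element $g\in G$. The centraliser of $g$ is the set of solutions of the equation $x^{-1}gx=g$, and the conjugacy problem asks whether $x^{-1}gx=h$ has any solution at all. These are the first instances of two questions about arbitrary finite systems of equations with constants in $G$. One is to describe the projections of their solution sets, which are called the \emph{Diophantine} sets. The other is the \emph{Diophantine problem}, which asks for an algorithm deciding whether a system has a solution. Over the ring $\Z$ the latter is Hilbert's tenth problem. The theorem of Davis, Putnam, Robinson and Matiyasevich settles both questions there: the Diophantine sets are precisely the recursively enumerable ones \cite{Matiyasevich}.

We study these questions for $\Aut(F_n)$ and $\Out(F_n)$, where $F_n$ is free of rank $n$. For the two equations above, the known results are positive. Andrew and Martino \cite{AM} proved that the centraliser of a linearly growing element of $\Out(F_n)$ is of type VF, following work of Krsti\'c and Vogtmann on finite order elements \cite{KV} and of Rodenhausen and Wade on Dehn twists \cite{RW}. Andrew, Guerch, Horbez and Wade have recently proved this for every element \cite{AGHW}. The conjugacy problem was solved for Dehn twists in \cite{CL} and for linear growth in \cite{KLV}, and the introduction of \cite{AGHW} lists many further cases. For general systems, we know of no previous answer to either question in any rank $n\geq3$.

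The usual analogies point in different directions. The Diophantine problem is solvable in free groups, by Makanin \cite{Makanin}, and in all hyperbolic groups, including $\Out(F_2)$, by Dahmani and Guirardel \cite{DG}. It is also solvable in right-angled Artin groups \cite{DM}, so containing $F_2\times F_2$ is no obstruction. It is unsolvable in $\GL_n(\Z)$ for $n\geq3$, where commutators of elementary matrices encode multiplication \cite{MS}. That argument has no counterpart in $\Out(F_n)$, whose solvable subgroups are virtually abelian \cite{BFH}.

There is a related question about free groups themselves. In a \emph{twisted equation}, given automorphisms may be applied to the unknowns. Makanin asked for an algorithm deciding whether such an equation has a solution in a free group \cite[Problem 10.26(b)]{Kourovka}. Bogopolski, Martino, Maslakova and Ventura gave one for the twisted conjugacy equation \cite{BMMV}. Dahmani and Guirardel gave one for all equations whose automorphisms generate a finite subgroup of $\Out(F_n)$ \cite{DG}. As far as we know, the general case has remained open.

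\subsection*{Results}

We use the following conventions throughout.

\begin{Con}\label{con}
\
\begin{itemize}
\item Automorphisms act on the right, so $g\phi$ is the image of $g$ under $\phi$.
\item We put $g^x=g\Ad(x)=x^{-1}gx$ and $[g,x]=g^{-1}g^x$. For a subgroup $N$ we put $g^N=\{g^x: x\in N\}$.
\item For $r>n$ we regard $F_n$ as a free factor of $F_r$. Extending automorphisms by the identity on the new basis elements embeds $\Aut(F_n)$ in both $\Aut(F_r)$ and $\Out(F_r)$.
\end{itemize}
\end{Con}

The main result says that two extra generators are enough for equations to express every condition that they possibly could.

\begin{restatable}{thm}{mainthm}\label{thm:main}
Let $n\geq2$, and let $G$ be either $\Aut(F_{n+2})$ or $\Out(F_{n+2})$. A subset of $\Aut(F_n)^m$ is Diophantine in $G$ if and only if it is recursively enumerable.
\end{restatable}

For example, every finitely generated subgroup of $\Aut(F_n)$ is Diophantine in $G$. For $n\geq 3$ these include subgroups which are not finitely presented and have unsolvable membership problem. The theorem also implies that the Diophantine problem in $G$ is unsolvable. This happens already for systems which closely resemble the conjugacy equation, and it persists in finite index subgroups.

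\begin{restatable}{thm}{undecidable}\label{thm:undecidable}
Let $r\geq4$, and let $G_0$ be a finite index subgroup of $\Aut(F_r)$ or $\Out(F_r)$. Then the Diophantine problem in $G_0$ is unsolvable.

More precisely, there are a finite subset of $G_0$, with centraliser $C$ in $G_0$, and elements $\Psi_1,\dots,\Psi_{k+1}\in G_0$, such that no algorithm decides whether an element of $G_0$ lies in
\[\Psi_1^C\,\Psi_2^C\cdots\Psi_{k+1}^C.\]
The $\Psi_j$ and the elements of the finite subset all have at most linear growth.
\end{restatable}

Both theorems come from results on twisted equations. The first part of the next theorem answers Makanin's question.

\begin{restatable}{thm}{twisted}\label{thm:twisted}
Let $n\geq2$.
\begin{enumerate}[(i)]
\item There are automorphisms $\beta_1,\dots,\beta_k$ of $F_{n+1}$, of at most linear growth, and an element $s\in F_{n+1}$, such that no algorithm decides, given $w\in F_{n+1}$, whether
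\[(y_1\beta_1)^{-1}(y_1\beta_2)\,(y_2\beta_2)^{-1}(y_2\beta_3)\cdots(y_k\beta_k)^{-1}y_k\;x^{-1}sx=w\]
has a solution $y_1,\dots,y_k,x$ in $F_{n+1}$.
\item A subset of $F_n^m$ is a projection of the solution set of a finite system of twisted equations over $F_{n+1}$ if and only if it is recursively enumerable.
\end{enumerate}
\end{restatable}

\begin{restatable}{cor}{firstorder}\label{cor:firstorder}
Let $n$ and $G$ be as in Theorem~\ref{thm:main}. A subset of $\Aut(F_n)^m$ is first-order definable in $G$, with parameters, if and only if it is arithmetical. The first-order theory of $G$ is undecidable, even without parameters.
\end{restatable}

Our methods do not decide the Diophantine problem in $\Aut(F_2)$, $\Aut(F_3)$ or $\Out(F_3)$. They also leave open Makanin's question in rank two, and for equations twisted by the powers of a single automorphism.

\subsection*{Proof Strategy}

If $A$ is a free group, then $A\times A$ acts on $A*\langle c\rangle$ by multiplying $c$ on the left and on the right. Miller \cite{Miller} and Bogopolski, Martino and Ventura \cite{BMV} used this action to obtain finitely generated groups $H$ of automorphisms whose orbits cannot be recognised algorithmically. There the unknown is an element of $H$. In a twisted equation the automorphisms are fixed in advance, and our main task is to remove that unknown. The following lemma does so.

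\begin{restatable}{lem}{hurwitz}\label{lem:hurwitz}
Let $N$ be a subgroup of a group $M$, and let $\alpha_1,\dots,\alpha_k\in M$ normalise $N$. Then for all $s\in N$ and $\delta\in\langle\alpha_1,\dots,\alpha_k\rangle$,
\[\alpha_1\cdots\alpha_k\,s^\delta\in\alpha_1^N\cdots\alpha_k^N\,s^N.\]
\end{restatable}

The number of factors does not depend on the length of $\delta$, so one equation accounts for the whole orbit of $s$. The proof consists of Hurwitz moves. It is the algebraic form of pushing a point around the punctures of a disc.

The equation may also have solutions for elements outside the orbit. In Proposition~\ref{prop:subgroups} we exclude those that matter by taking $s$ to be a high power of a suitable word and applying an $H$-invariant quasimorphism. This shows that every finitely generated subgroup of $A\times A$ is defined by twisted equations. Higman's embedding theorem then gives all recursively enumerable sets. Earlier undecidability results for words added counting or abelianisation constraints to the equations \cite{BS,CG}. Here such constraints are themselves expressed by equations.

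Finally, Proposition~\ref{prop:centraliser} exhibits $F_{n+1}$ inside $\Aut(F_{n+2})$ and $\Out(F_{n+2})$ as the centraliser of finitely many elements of at most linear growth. Every automorphism of this centraliser is induced by conjugation, so twisted equations become ordinary ones.

\section{An Illustrative Example}\label{sec:example}

We first show the mechanism in rank three. Let $A=F(a,b)$ and $F=F(a,b,c)$. For $u,v\in A$, let $\tau_{u,v}$ be the automorphism
\[
\begin{array}{rcl}
a&\mapsto&a\\
b&\mapsto&b\\
c&\mapsto&ucv^{-1}.
\end{array}
\]
Suppose we want to express that $(u,v)=(a^j,b^j)$ for some $j$. Put $\beta=\tau_{a,b}$, fix $s\in F$, and consider the equation
\begin{equation}\label{eq:example}
(y\beta)^{-1}\,y\;x^{-1}sx=s\tau_{u,v}
\end{equation}
in the unknowns $x,y$. Its right hand side is an ordinary word in $u$, $v$ and constants.

If $(u,v)=(a^j,b^j)$ with $j\geq1$, the right hand side is $s\beta^j$. Put
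\[p=(s\beta^{j-1})\cdots(s\beta^2)(s\beta),\qquad y=(ps)^{-1},\qquad x=p^{-1}.\]
Then $(ps)\beta=(s\beta^j)p$, and the left hand side is $(s\beta^j)p\cdot s^{-1}p^{-1}\cdot psp^{-1}=s\beta^j$. So the unknown $y$ records all the intermediate points of the orbit.

The converse depends on $s$. It fails for $s=c$, since \eqref{eq:example} then has a solution whenever $u=v$. Take instead $z=ccacb$ and $s=z^{40}$. The word $ccacbc$ occurs $39$ times in $s$. We shall count, with signs, the occurrences of this word and of the words into which the powers of $\beta$ transform it. The counts for $s$ and for the left hand side of \eqref{eq:example} differ by at most $36$, whatever $x$ and $y$ are. If $(u,v)$ is not a power of $(a,b)$, the count for the right hand side is zero, so there is no solution.

With several automorphisms the solutions are harder to write down, but Lemma~\ref{lem:hurwitz} provides them. For instance, put
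\[\beta_1=\tau_{a,a},\qquad\beta_2=\tau_{b,b},\qquad\beta_3=\tau_{[a,b],1}.\]
By Proposition~\ref{prop:subgroups} and Lemma~\ref{lem:mihailova}, an element $u\in A$ lies in $[A,A]$ if and only if
\[(y_1\beta_1)^{-1}(y_1\beta_2)(y_2\beta_2)^{-1}(y_2\beta_3)(y_3\beta_3)^{-1}y_3\;x^{-1}z^{80}x=\big((uc)^2a(uc)b\big)^{80}\]
has a solution in $F$. Without automorphisms, no proper non-abelian subgroup of $F$ can be defined, even by an arbitrary first-order formula \cite{KM}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection*{Diophantine Sets}

\begin{defn}
An \emph{equation} over a group $G$ has the form $w=1$, where $w$ is a word in elements of $G$ and unknowns $x_i^{\pm1}$. In a \emph{twisted equation}, the letters $(x_i\phi)^{\pm1}$ are also allowed, for specified automorphisms $\phi$ of $G$.

A subset of $G^m$ is \emph{Diophantine} in $G$ if it is the projection to the first $m$ coordinates of the solution set of a finite system of equations. \emph{Twisted Diophantine} sets are defined in the same way.
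\end{defn}

Both classes are closed under finite intersections and projections. We may also substitute words for the variables in a condition of either kind, by introducing new unknowns equal to those words.

The groups $F_n$, $\Aut(F_n)$ and $\Out(F_n)$ are finitely generated and have solvable word problem. A set of tuples of their elements is \emph{recursively enumerable} if some algorithm lists words representing exactly those tuples. For a subset of a finitely generated subgroup, it makes no difference whether we use generators of the subgroup or of the whole group. Diophantine and twisted Diophantine sets in these groups are recursively enumerable, since we can test all values of the unknowns in turn. This is the easy direction of Theorems~\ref{thm:main} and~\ref{thm:twisted}(ii).

\subsection*{Twists of a Free Splitting}

Let $A$ be a non-abelian free group of finite rank. Every $x\in A*\langle c\rangle$ has a unique \emph{normal form}
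\begin{equation}\label{eq:normal}
x=s_0c^{\varepsilon_1}s_1\cdots c^{\varepsilon_\ell}s_\ell,
\end{equation}
with \emph{signs} $\varepsilon_j=\pm1$ and \emph{syllables} $s_j\in A$, where $s_j\neq1$ whenever $0<j<\ell$ and $\varepsilon_j=-\varepsilon_{j+1}$. Similarly, a conjugacy class which does not meet $A$ has a \emph{cyclic normal form} $c^{\varepsilon_1}s_1\cdots c^{\varepsilon_\ell}s_\ell$ with $\ell\geq1$. Here the indices are read modulo $\ell$, and the form is unique up to cyclic permutation.

For $u,v\in A$, let $\tau_{u,v}$ be the automorphism which fixes $A$ pointwise and sends $c$ to $ucv^{-1}$. The map $(u,v)\mapsto\tau_{u,v}$ is a homomorphism from $A\times A$. In particular $c\tau_{u,v}^j=u^jcv^{-j}$, so these automorphisms have at most linear growth. The homomorphism is injective, even into $\Out(A*\langle c\rangle)$, because $A$ has trivial centraliser.

\begin{lem}\label{lem:syllables}
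Let $x$ have normal form \eqref{eq:normal}. The normal form of $x\tau_{u,v}$ has the same signs, and its $j$th syllable is obtained from $s_j$ as follows.
\begin{itemize}
\item If $j>0$, multiply on the left by $v^{-1}$ when $\varepsilon_j=1$, and by $u^{-1}$ when $\varepsilon_j=-1$.
\item If $j<\ell$, multiply on the right by $u$ when $\varepsilon_{j+1}=1$, and by $v$ when $\varepsilon_{j+1}=-1$.
\end{itemize}
For a cyclic normal form, both rules apply to every syllable. If $1\neq a\in A$, then the fixed subgroup of $\tau_{a,a}$ is $A$.
\end{lem}

\begin{proof}
Substitute $ucv^{-1}$ for $c$ and $vc^{-1}u^{-1}$ for $c^{-1}$. A syllable between opposite signs is replaced by a conjugate, so it remains non-trivial and the result is a normal form. If $\ell\geq1$, then $\tau_{a,a}$ replaces $s_0$ by $s_0a$, and so it does not fix $x$.
\end{proof}

\subsection*{Products of Conjugacy Classes}

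We now prove the lemma stated in the introduction.

\hurwitz*

\begin{proof}
Let $\alpha$ normalise $N$. For $t\in N$ we have $t\alpha^N=\alpha^Nt$, and therefore
\begin{equation}\label{eq:move1}
s^N\alpha^N=\alpha^Ns^N.
\end{equation}
On the other hand, each $\alpha'\in\alpha^N$ lies in the coset $\alpha N$. Conjugation by $\alpha'$ thus carries $s^N$ onto $(s^\alpha)^N$, so $s^N\alpha'=\alpha'(s^\alpha)^N$. Taking the union over $\alpha'$ and using \eqref{eq:move1} gives
\begin{equation}\label{eq:move2}
\alpha^Ns^N=\alpha^N(s^\alpha)^N.
\end{equation}

Write $\Pi(s)=\alpha_1^N\cdots\alpha_k^Ns^N$. By \eqref{eq:move1} we can move the last factor until it stands directly after $\alpha_j^N$, then apply \eqref{eq:move2}, and then move it back. Hence $\Pi(s)=\Pi(s^{\alpha_j})$ for every $j$ and every $s\in N$. It follows that $\Pi(s)=\Pi(s^\delta)$, and this set contains $\alpha_1\cdots\alpha_ks^\delta$.
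\end{proof}

To turn such products into twisted equations we change generators. Given $\beta_1,\dots,\beta_k\in M$, put $\beta_{k+1}=1$ and $\alpha_j=\beta_j\beta_{j+1}^{-1}$. The $\alpha_j$ generate the same subgroup as the $\beta_j$, and $\alpha_1\cdots\alpha_k=\beta_1$. For any $y$ we have $\beta_j^{-1}\alpha_j^{y}\beta_{j+1}=(y^{\beta_j})^{-1}y^{\beta_{j+1}}$. Multiplying these identities in order gives
\begin{equation}\label{eq:telescope}
\alpha_1^{y_1}\cdots\alpha_k^{y_k}\,s^x=\beta_1\cdot\Big(\prod_{j=1}^k\big(y_j^{\beta_j}\big)^{-1}y_j^{\beta_{j+1}}\Big)s^x.
\end{equation}

\subsection*{Counting Quasimorphisms}

We use a version of Brooks's counting quasimorphisms \cite{Brooks}, in which an infinite set of words is counted at once. Counting syllables in order to obtain invariance under automorphisms is a known device, used for instance in \cite{Karlhofer}.

The group $A\times A$ acts on the right on the set $A^3$ by
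\begin{equation}\label{eq:action}
(s_1,s_2,s_3)\cdot(u,v)=(v^{-1}s_1u,\;v^{-1}s_2u,\;v^{-1}s_3u).
\end{equation}

\begin{defn}
Let $\Omega\subseteq A^3$ and $x\in A*\langle c\rangle$. Write $x$ as a reduced word in $c$ and a basis of $A$. Let $\nu_\Omega(x)$ be the number of occurrences in it of subwords $cs_1cs_2cs_3c$ with $(s_1,s_2,s_3)\in\Omega$, where occurrences may overlap. Put
\[q_\Omega(x)=\nu_\Omega(x)-\nu_\Omega(x^{-1}).\]
\end{defn}

\begin{lem}\label{lem:quasimorphism}
The function $q=q_\Omega$ satisfies $q(x^{-1})=-q(x)$ and
\[|q(xy)-q(x)-q(y)|\leq9\]
for all $x,y$. If $\Omega\cdot(u,v)=\Omega$, then $q(x\tau_{u,v})=q(x)$ for all $x$.
\end{lem}

\begin{proof}
The first identity holds by definition. Suppose there is no cancellation in the product $xy$. An occurrence which is contained in neither factor has one, two or three of its four letters $c$ in $x$, and it is determined by that number. So
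\[0\leq\nu_\Omega(xy)-\nu_\Omega(x)-\nu_\Omega(y)\leq3.\]
The same holds for $y^{-1}x^{-1}$, and hence $|q(xy)-q(x)-q(y)|\leq3$ in this case.

In general, write $x=x't$, $y=t^{-1}y'$ and $xy=x'y'$, with no cancellation in any of the three products. Apply the previous estimate to each, and use $q(t)+q(t^{-1})=0$.

Finally, Lemma~\ref{lem:syllables} shows that the occurrences of words $cs_1cs_2cs_3c$ in $x$ correspond bijectively to those in $x\tau_{u,v}$, and that the triples are transformed by \eqref{eq:action}. Thus $\nu_\Omega$ is invariant under $\tau_{u,v}$, and so is $q$.
\end{proof}

\subsection*{The Theorems of Mihailova and Higman}

We need two classical results, together with the Novikov--Boone theorem that some finitely presented group has unsolvable word problem. All three can be found in \cite[Chapter IV]{LS}.

\begin{lem}[Mihailova \cite{Mihailova}]\label{lem:mihailova}
Let $B$ be a free group with finite basis $E$, and let $R$ be the normal closure of $r_1,\dots,r_l\in B$. The elements $(e,e)$ for $e\in E$, and $(r_i,1)$ for $1\leq i\leq l$, generate the subgroup
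\[H_R=\{(y,y')\in B\times B: yR=y'R\}.\]
In particular, $y\in R$ if and only if $(y,1)\in H_R$.
\end{lem}

\begin{thm}[Higman \cite{Higman}]\label{thm:higman}
A finitely generated group with a recursively enumerable set of defining relators embeds in a finitely presented group.
\end{thm}

Every free group $B$ of finite rank embeds in $A$. Choosing $B/R$ with unsolvable word problem in Lemma~\ref{lem:mihailova} therefore gives a finitely generated subgroup of $A\times A$ with unsolvable membership problem.

\section{Proof of the theorems}

\subsection*{Notation and Subgroups of \texorpdfstring{$A\times A$}{A x A}}

\begin{Not}\label{not:main}
\
\begin{itemize}
\item $A=F_n$, where $n\geq2$, has basis $a_1,\dots,a_n$. We put $a=a_1$ and $b=a_2$.
\item $F=A*\langle c\rangle=F_{n+1}$ and $\widehat F=F*\langle d\rangle=F_{n+2}$.
\item $\tau_{u,v}\in\Aut(F)$, for $u,v\in A$, is the twist defined in Section~\ref{sec:preliminaries}.
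\item $z=ccacb\in F$.
\item $G$ is either $\Aut(\widehat F)$ or $\Out(\widehat F)$. We use the same symbol for an automorphism of $\widehat F$ and for its image in $G$.
\end{itemize}
\end{Not}

The next proposition is the central step.

\begin{prop}\label{prop:subgroups}
Let $H\leq A\times A$ be generated by $(u_1,v_1),\dots,(u_k,v_k)$. Put $\beta_j=\tau_{u_j,v_j}$ and $\beta_{k+1}=1$. Let $s=z^P$, where $P\geq20(k+1)$, and let $N\leq F$ be any subgroup which contains $s$ and satisfies $N\beta_j=N$ for all $j$. For $(u,v)\in A\times A$, consider the equation
\begin{equation}\label{eq:main}
\Big(\prod_{j=1}^k(y_j\beta_j)^{-1}(y_j\beta_{j+1})\Big)\,x^{-1}sx=s\tau_{u,v}
\end{equation}
in the unknowns $y_1,\dots,y_k,x$. The following are equivalent:
\begin{enumerate}[(i)]
\item $(u,v)\in H$;
\item equation \eqref{eq:main} has a solution in $N$;
\item equation \eqref{eq:main} has a solution in $F$.
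\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (i) holds, so that $\delta=\tau_{u,v}$ lies in $\langle\beta_1,\dots,\beta_k\rangle$. We work in $M=F\rtimes\Aut(F)$, where conjugating $y\in F$ by an automorphism gives its image under that automorphism. Put $\alpha_j=\beta_j\beta_{j+1}^{-1}$. Lemma~\ref{lem:hurwitz} provides $y_1,\dots,y_k,x\in N$ with
\[\alpha_1^{y_1}\cdots\alpha_k^{y_k}s^x=\beta_1s^\delta.\]
By \eqref{eq:telescope} these solve \eqref{eq:main}. So (i) implies (ii), which clearly implies (iii).

Now suppose that $(u,v)\notin H$. Let $\Omega\subseteq A^3$ be the $H$-orbit of $(1,a,b)$ under the action \eqref{eq:action}, and put $q=q_\Omega$. We claim that
\begin{equation}\label{eq:values}
q(s)=P-1\qquad\text{and}\qquad q(s\tau_{u,v})=0.
\end{equation}

All the signs of $s$ and of $s\tau_{u,v}$ are positive, so their inverses contribute nothing to $q$. The triples which occur in $s$ are
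\[(1,a,b),\qquad(a,b,1),\qquad(b,1,a),\]
and the first occurs exactly $P-1$ times. The conjugacy class of $s_1^{-1}s_2$ is an invariant of the $(A\times A)$-orbit of $(s_1,s_2,s_3)$. For our three triples it is the class of $a$, $a^{-1}b$ and $b^{-1}$ respectively. So no translate of the second or third triple lies in $\Omega$. In particular $q(s)=P-1$.

The triples which occur in $s\tau_{u,v}$ are the translates of these three by $(u,v)$, and it remains to consider $(1,a,b)\cdot(u,v)$. If $(u',v')$ fixes $(1,a,b)$, then $u'=v'$ and this element commutes with $a$ and $b$, so it is trivial. Hence $(1,a,b)\cdot(u,v)\in\Omega$ would force $(u,v)\in H$. This proves \eqref{eq:values}.

For any values of the unknowns in $F$, the left hand side of \eqref{eq:main} is a product of $2k+3$ factors. By Lemma~\ref{lem:quasimorphism}, $q$ is invariant under each $\beta_j$ and changes sign under inversion. The values of $q$ on the factors therefore add up to $q(s)$, and the value on their product differs from $q(s)$ by at most $9(2k+2)$. Since $18(k+1)<P-1$, this value is not zero. By \eqref{eq:values}, equation \eqref{eq:main} has no solution in $F$. So (iii) implies (i).
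\end{proof}

\begin{cor}\label{cor:subgroups}
Every finitely generated subgroup $H\leq A\times A$ is twisted Diophantine in $F$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:syllables}, the equations $u\tau_{a,a}=u$ and $v\tau_{a,a}=v$ say that $u,v\in A$. For such $u$ and $v$,
\[s\tau_{u,v}=\big((ucv^{-1})^2\,a\,(ucv^{-1})\,b\big)^P,\]
which is a fixed word in $u$, $v$ and constants. With this right hand side, \eqref{eq:main} is a twisted equation in $u,v,y_1,\dots,y_k,x$. By Proposition~\ref{prop:subgroups}, the solution set of the three equations projects onto $H$.
\end{proof}

\subsection*{Recursively Enumerable Sets of Words}

\twisted*

\begin{proof}
For (i), apply Proposition~\ref{prop:subgroups}, with $N=F$, to a finitely generated subgroup $H\leq A\times A$ with unsolvable membership problem. The word $w=s\tau_{u,v}$ can be computed from $(u,v)$, and the equation has a solution exactly when $(u,v)\in H$.

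For (ii), let $S\subseteq A^m$ be recursively enumerable. We first encode $S$ in a word problem, in the standard way. Let $D=A_1*\cdots*A_m$ be a free product of $m$ copies of $A$. For $\mathbf x=(x_1,\dots,x_m)\in A^m$, let $\overline{\mathbf x}\in D$ be the product, in order, of the copies of the $x_i$ in the $A_i$. The map $\mathbf x\mapsto\overline{\mathbf x}$ is injective. Define
\[Q=\big\langle\,D*\langle p\rangle,\ t\ \big|\ [t,p^{\overline{\mathbf x}}]=1\text{ for all }\mathbf x\in S\,\big\rangle.\]
This is an HNN extension of $D*\langle p\rangle$ in which $t$ centralises $K=\langle p^{\overline{\mathbf x}}:\mathbf x\in S\rangle$. By Britton's lemma, an element of $D*\langle p\rangle$ commutes with $t$ if and only if it lies in $K$. The elements $p^g$, for $g\in D$, form a free basis of the normal closure of $p$ in $D*\langle p\rangle$, so $p^{\overline{\mathbf x}}\in K$ if and only if $\mathbf x\in S$. Hence, for every $\mathbf x\in A^m$,
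\begin{equation}\label{eq:encode}
\mathbf x\in S\iff[t,p^{\overline{\mathbf x}}]=1\text{ in }Q.
\end{equation}

By Theorem~\ref{thm:higman}, $Q$ embeds in a group $B/R$, where $B$ is free of finite rank and $R$ is the normal closure of a finite set. We identify $B$ with a subgroup of $A$. Since $A$ is free, each composite $A\cong A_i\to Q\to B/R$ lifts to a homomorphism $\theta_i\colon A\to B$. Choose lifts $\tilde p,\tilde t\in B$ of $p$ and $t$.

Let $H_i=\{(x,x\theta_i):x\in A\}$, and let $H_R$ be the subgroup of Lemma~\ref{lem:mihailova}. All of these are finitely generated subgroups of $A\times A$. By \eqref{eq:encode}, a tuple $\mathbf x\in F^m$ lies in $S$ if and only if there are $x_1',\dots,x_m'\in F$ with
\[(x_i,x_i')\in H_i\quad(1\leq i\leq m),\qquad\big([\,\tilde t,\ \tilde p^{\,x_1'\cdots x_m'}],\ 1\big)\in H_R.\]
Each of these conditions is twisted Diophantine by Corollary~\ref{cor:subgroups}, so $S$ is twisted Diophantine. The converse was noted in Section~\ref{sec:preliminaries}.
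\end{proof}

\begin{rem}
Only automorphisms of the form $\tau_{u,v}$ occur in these equations. After adding unknowns for intermediate images, it is enough to use the $2n$ Nielsen transformations $\tau_{a_i,1}$ and $\tau_{1,a_i}$, whatever the set $S$ is.
\end{rem}

\subsection*{The Free Group as a Centraliser}

We now apply the constructions of Section~\ref{sec:preliminaries} one rank higher, to $\widehat F=F*\langle d\rangle$.

\begin{Not}
For $x\in F$, let $\lambda_x$, $\rho_x$ and $\iota$ be the automorphisms of $\widehat F$ which fix $F$ pointwise and satisfy
\[d\lambda_x=xd,\qquad d\rho_x=dx^{-1},\qquad d\iota=d^{-1}.\]
Automorphisms of $F$ are extended to $\widehat F$ by fixing $d$.
\end{Not}

The maps $\lambda$ and $\rho$ are injective homomorphisms from $F$ to $G$, and their images commute. For $\phi\in\Aut(F)$ and $x\in F$ we have
\begin{equation}\label{eq:conjugation}
\phi^{-1}\rho_x\phi=\rho_{x\phi},\qquad\iota^{-1}\rho_x\iota=\lambda_x.
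\end{equation}

\begin{prop}\label{prop:centraliser}
Let $E$ be a finite generating set of a finite index subgroup $F_0\leq F$. Then the centraliser in $G$ of $\{\lambda_e,\Ad(e):e\in E\}$ is $\rho(F)$.
\end{prop}

Here $\Ad(e)$ is an inner automorphism of $\widehat F$, so it imposes no condition when $G=\Out(\widehat F)$.

\begin{proof}
Each $\rho_x$ commutes with $\lambda_e$, and it commutes with $\Ad(e)$ because it fixes $e$. For the converse we begin with $G=\Out(\widehat F)$. Let $\psi\in\Aut(\widehat F)$ commute with every $\lambda_x$, for $x\in F_0$, up to inner automorphisms.

We first show that $\psi$ can be assumed to preserve $F$. By Lemma~\ref{lem:syllables}, $\lambda_x$ replaces a syllable $s_j$ lying between the signs $(\varepsilon_j,\varepsilon_{j+1})$ as follows:
\[
\begin{array}{c|cccc}
(\varepsilon_j,\varepsilon_{j+1})&(1,1)&(-1,-1)&(-1,1)&(1,-1)\\ \hline
\text{new syllable}&s_jx&x^{-1}s_j&x^{-1}s_jx&s_j.
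\end{array}
\]
In the first three cases the new syllable takes infinitely many values as $x$ ranges over $F_0$. In the third case this is because $s_j\neq1$, so that its centraliser is cyclic. Every cyclic normal form has a syllable of one of these three kinds. Therefore the conjugacy classes fixed by all of $\lambda(F_0)$ are exactly those which meet $F$.

The automorphism $\psi$ permutes these classes, so every element of $F\psi$ is conjugate into $F$. In other words, every element of $F\psi$ fixes a vertex in the Bass--Serre tree of $\widehat F$, viewed as an HNN extension of $F$ over the trivial group. Being finitely generated, $F\psi$ fixes a vertex \cite[I.6.5]{Serre}. After composing $\psi$ with an inner automorphism we have $F\psi\leq F$. Now $F\psi$ is a free factor of $\widehat F$, hence of $F$, and it has the same rank as $F$. Thus $F\psi=F$.

For $x\in F_0$, both $\psi^{-1}\lambda_x\psi$ and $\lambda_x$ fix $F$ pointwise, and they differ by an inner automorphism. Since $F$ has trivial centraliser in $\widehat F$, they are equal. Evaluating $\psi\lambda_x=\lambda_x\psi$ at $d$ gives
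\begin{equation}\label{eq:commute}
(d\psi)\lambda_x=(x\psi)(d\psi)\qquad\text{for all }x\in F_0.
\end{equation}
Let $d\psi$ have normal form $s_0d^{\varepsilon_1}s_1\cdots d^{\varepsilon_\ell}s_\ell$. We have $\ell\geq1$, as $\psi$ is surjective. By \eqref{eq:commute}, no $\lambda_x$ with $x\in F_0$ changes any syllable other than $s_0$. Applied to $s_\ell$, this shows that $\varepsilon_\ell=1$. If $\ell\geq2$, then $s_{\ell-1}$ would be of the first or third kind in the table, which is impossible. So $d\psi=s_0ds_1$.

Equation \eqref{eq:commute} now gives $x\psi=s_0xs_0^{-1}$ for all $x\in F_0$. Every element of $F$ has a positive power in $F_0$, and roots in $F$ are unique, so this holds for all $x\in F$. Hence $\psi\Ad(s_0)$ fixes $F$ pointwise and sends $d$ to $ds_1s_0$. It lies in $\rho(F)$, as required.

Now let $G=\Aut(\widehat F)$, and let $\psi$ lie in the centraliser. By the case just proved, $\psi=\rho_y\Ad(g)$ for some $y\in F$ and $g\in\widehat F$. Since $\psi$ commutes with each $\Ad(e)$, it fixes $F_0$ pointwise. So $g$ centralises the non-abelian group $F_0$, and $g=1$.
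\end{proof}

\begin{cor}\label{cor:translate}
If $S\subseteq F^m$ is twisted Diophantine in $F$, then its image $\rho(S)\subseteq G^m$ is Diophantine in $G$.
\end{cor}

\begin{proof}
Take a finite system of twisted equations defining $S$. Replace each unknown $x$ by an unknown $X$ in $G$, each letter $x\phi$ by the word $\phi^{-1}X\phi$, and each constant $g$ by $\rho_g$. For every unknown, add the finitely many commutation equations of Proposition~\ref{prop:centraliser}, which say that $X\in\rho(F)$. By \eqref{eq:conjugation} and the injectivity of $\rho$, the solutions of the new system are exactly the images under $\rho$ of the solutions of the old one.
\end{proof}

\subsection*{Equations in the Automorphism Groups}

It remains to put these pieces together.

\undecidable*

\begin{proof}
Put $n=r-2$, so that $G_0$ has finite index in $G$. The subgroup
\[F_0=\{x\in F:\lambda_x\in G_0\text{ and }\Ad(x)\in G_0\}\]
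has finite index in $F$. Let $E$ be a finite generating set for it, and let $C$ be the centraliser in $G_0$ of $\{\lambda_e,\Ad(e):e\in E\}$. By Proposition~\ref{prop:centraliser}, $C=\rho(F)\cap G_0$. So $C=\rho(N)$ for a finite index subgroup $N\leq F$.

Let $L=\{(u,v)\in A\times A:\tau_{u,v}\in G_0\}$. This subgroup has finite index, so its membership problem is solvable. Choose a finitely generated subgroup $H'\leq A\times A$ with unsolvable membership problem, and put $H=H'\cap L$. Then $H$ is finitely generated. As $H'$ is a finite union of cosets of $H$, membership in $H$ is unsolvable, and it remains so for elements known to lie in $L$.

Choose $k$ generators for $H$, define $\beta_j$ as in Proposition~\ref{prop:subgroups}, and put $\alpha_j=\beta_j\beta_{j+1}^{-1}$. The $\beta_j$ lie in $G_0$ and normalise $\rho(F)$, so they normalise $C$. By \eqref{eq:conjugation} this means that $N\beta_j=N$. Choose $P\geq20(k+1)$ such that $s=z^P$ lies in $N$, and put
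\[\Psi_j=\alpha_j\quad(1\leq j\leq k),\qquad\Psi_{k+1}=\rho_s.\]
These are elements of $G_0$ of at most linear growth.

Given $(u,v)\in L$, we can compute the element $\Phi=\beta_1\tau_{u,v}^{-1}\rho_s\tau_{u,v}$ of $G_0$. By \eqref{eq:telescope} and \eqref{eq:conjugation}, $\Phi$ lies in $\Psi_1^C\cdots\Psi_{k+1}^C$ if and only if \eqref{eq:main} has a solution in $N$. By Proposition~\ref{prop:subgroups}, this happens if and only if $(u,v)\in H$. So membership in the product is undecidable.

Finally, $\Phi$ lies in the product exactly when the finite system
\[\Psi_1^{X_1}\cdots\Psi_{k+1}^{X_{k+1}}=\Phi,\qquad[X_j,\lambda_e]=[X_j,\Ad(e)]=1\quad(1\leq j\leq k+1,\ e\in E)\]
has a solution in $G_0$. Hence the Diophantine problem in $G_0$ is unsolvable.
\end{proof}

\mainthm*

\begin{proof}
Diophantine sets are recursively enumerable, as noted in Section~\ref{sec:preliminaries}. For the converse, we first recover an automorphism of $A$ from its values on the basis. We claim that, for $\phi\in\Aut(A)$, the element $\Phi=\phi$ is the only solution in $G$ of
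\begin{equation}\label{eq:recover}
[\Phi,\iota]=[\Phi,\Ad(d)]=[\Phi,\rho_c]=1,\qquad\Phi^{-1}\rho_{a_i}\Phi=\rho_{a_i\phi}\quad(1\leq i\leq n).
\end{equation}

It is a solution by \eqref{eq:conjugation}, since $\phi$ preserves $A$ and fixes $c$ and $d$. If $\Phi$ is any solution, then $\chi=\Phi\phi^{-1}$ commutes with $\iota$, with $\Ad(d)$ and with all of $\rho(F)$. By \eqref{eq:conjugation} it also commutes with $\lambda(F)$. Proposition~\ref{prop:centraliser}, applied in $\Out(\widehat F)$, shows that the outer class of $\chi$ lies in $\rho(F)$. It is central in this non-abelian free group, and so it is trivial. This proves the claim when $G=\Out(\widehat F)$. When $G=\Aut(\widehat F)$ we obtain $\chi=\Ad(g)$, where $g$ commutes with $d$ and is fixed by $\iota$. The first condition gives $g\in\langle d\rangle$, and the second then gives $g=1$.

Now let $S\subseteq\Aut(A)^m$ be recursively enumerable. Then so is
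\[S'=\big\{(a_i\phi_j)_{i,j}:(\phi_1,\dots,\phi_m)\in S\big\}\subseteq A^{nm}.\]
By Theorem~\ref{thm:twisted}(ii) and Corollary~\ref{cor:translate}, the set $\rho(S')$ is Diophantine in $G$. By the claim, a tuple $(\Phi_1,\dots,\Phi_m)\in G^m$ lies in $S$ if and only if there is $(X_{ij})\in\rho(S')$ such that
\[[\Phi_j,\iota]=[\Phi_j,\Ad(d)]=[\Phi_j,\rho_c]=1,\qquad\Phi_j^{-1}\rho_{a_i}\Phi_j=X_{ij}\]
for all $i$ and $j$. Hence $S$ is Diophantine in $G$.
\end{proof}

\firstorder*

\begin{proof}
Since $G$ is finitely generated with solvable word problem, its definable sets are arithmetical. Conversely, identify $\Aut(F_n)$ with $\N$ by a computable bijection. Arithmetical sets are obtained from recursively enumerable ones by finitely many projections and complementations within powers of $\Aut(F_n)$. By Theorem~\ref{thm:main}, the recursively enumerable sets, including $\Aut(F_n)$ itself, are definable in $G$. So all arithmetical sets are definable.

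In particular, $G$ interprets $(\N,+,\times)$ using finitely many parameters. Robinson's arithmetic is finitely axiomatised and essentially undecidable, so any structure with this property has undecidable first-order theory \cite{TMR}.
\end{proof}

\end{document}
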